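\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Discontinuity of the entropy and the drift of random walks with fixed finite support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the asymptotic entropy and the drift of a random walk on a group as functions of the weights, the finite support being fixed. We construct a solvable group on which, for every generating support, both functions are discontinuous at Lebesgue-almost every point. This answers a question of Erschler and Kaimanovich in the negative. On this group all such walks with rational weights have the Liouville property, and almost all walks do not. The proof stores the logarithmic slopes of a sequence of diagonal matrix products in a tower of cyclic groups, and detects their one-point Lyapunov spectra in a Green function.
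\end{abstract}

\tableofcontents

\section{Introduction and main result}

Let $G$ be a finitely generated group with a word length $|\cdot|$, and let $B\subset G$ be a finite set that generates $G$ as a semigroup. Denote by $\mathscr P(B)$ the open simplex of probability measures whose support is exactly $B$. Given $\mu\in\mathscr P(B)$, take independent random variables $g_1,g_2,\dots$ with law $\mu$ and put $W_n=g_1\cdots g_n$. The \emph{asymptotic entropy} and the \emph{drift} of $\mu$ are
$$
h(\mu)=\lim_{n\to\infty}\frac1n H(W_n)
\qquad\text{and}\qquad
\ell(\mu)=\lim_{n\to\infty}\frac1n\E|W_n|,
$$
where $H$ is the Shannon entropy. Both limits exist by subadditivity. The question of Erschler and Kaimanovich is whether $h$ and $\ell$ are always continuous on $\mathscr P(B)$.

Call a vector $(u,v)\in\R^2$ \emph{resonant} if $qu=pv$ for some $(p,q)\in\Z^2\setminus\{0\}$. Call it \emph{Diophantine} if there are $c,\kappa>0$ such that
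$$
|qu-pv|\ge c\,(|p|+|q|)^{-\kappa}\quad\text{for every }(p,q)\in\Z^2\setminus\{0\}.
$$
Lebesgue-almost every vector is Diophantine. Given a homomorphism $\pi:G\to\Z^2$, the \emph{mean} of $\mu$ is $\bar\mu=\sum_g\mu(g)\pi(g)\in\R^2$.

We prove the following.

\begin{main}\label{thmA}
There exist a finitely generated solvable group $G$, a word length on $G$, and a surjective homomorphism $\pi:G\to\Z^2$ with the following properties. Let $B$ be any finite set generating $G$ as a semigroup, and let $\mu\in\mathscr P(B)$.
\begin{enumerate}[label=(\roman*)]
\item If $\bar\mu$ is resonant, then $h(\mu)=0$ and $\ell(\mu)=\|\bar\mu\|_1$. Moreover, there are $C,\gamma>0$, depending on $\mu$, such that $h(\mu')\le C\|\mu'-\mu\|_1^\gamma$ for every $\mu'\in\mathscr P(B)$.
\item If $\bar\mu$ is Diophantine, then $h(\mu)>0$ and $\ell(\mu)>\|\bar\mu\|_1$.
\item The functions $h$ and $\ell$ are both discontinuous at Lebesgue-almost every point of $\mathscr P(B)$.
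\end{enumerate}
\end{main}

Thus the Liouville property on $G$, which is equivalent to $h(\mu)=0$, depends on the arithmetic of the weights. It holds whenever they are rational and fails for almost every choice of them. The group is explicit: it is generated by five elements and has derived length at most four.

\subsection{Context}

The asymptotic entropy was introduced by Avez~\cite{Ave72}. Its relation to bounded harmonic functions was established by Derriennic~\cite{Der80} and Kaimanovich, Vershik~\cite{KV83}. Both $h$ and $\ell$ are upper semicontinuous on $\mathscr P(B)$, being infima of continuous functions.

Erschler, Kaimanovich~\cite{EK13} raised the continuity problem and solved it affirmatively for hyperbolic groups. For these groups Ledrappier~\cite{Led13} obtained Lipschitz continuity and Gou\"ezel~\cite{Gou17} obtained analyticity. Mathieu, Sisto~\cite{MS20} proved Lipschitz regularity for acylindrically hyperbolic groups. More recently, Silva~\cite{Sil25} proved continuity of the entropy for a large class of wreath products, and for several other groups whose Poisson boundary is known.

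Discontinuities were known to occur when the support is allowed to change; see Erschler~\cite{Ers11}. The problem on a fixed open simplex $\mathscr P(B)$ is recorded in the survey of Gilch, Ledrappier~\cite{GL13}. To our knowledge, no discontinuity was known there, for either function, on any group.

The parallel theory for random matrices has positive answers. Avila, Eskin, Viana~\cite{AEV} proved continuity of the Lyapunov exponents for compactly supported laws. Barrientos~\cite{Bar26} proved pointwise H\"older continuity of the top exponent where it is simple. At the other extreme, Liu, Viana~\cite{LV26} proved pointwise log-H\"older continuity at semisimple laws with one-point spectrum. Their idea is that, at such a law, the logarithmic slope between two conformal blocks is a centered random walk. It spreads diffusively, and the resulting polynomial estimate survives a perturbation up to a time determined by the size of the perturbation. A similar competition between perturbation and diffusive spreading appears in our example, at infinitely many laws and time scales at once. No theorem of~\cite{LV26} is needed.

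Several ingredients have known origins. Detecting a boundary through the stabilization of lamps goes back to~\cite{KV83}. The control of permutational wreath products by inverted orbits is due to Bartholdi, Erschler~\cite{BE17}; see also Amir, Vir\'ag~\cite{AV17}. Lemma~\ref{lemma:compare} is a variant of the sector condition for centered walks, as in Mathieu~\cite{Mat06}. Series like \eqref{eq:series} occur in recurrence criteria for locally finite abelian groups, as in Flatto, Pitt~\cite{FP74}. The new ingredient is a Schreier graph whose recurrence depends on the arithmetic of the mean.

The discontinuities in Theorem~\ref{thmA} occur at measures with nonzero mean. We do not settle the version of the problem in which only symmetric measures are allowed.

\subsection{Outline of the proof}

The following heuristic example shows the mechanism. Consider a finitely supported random walk on $\Z^2=\langle x,y\rangle$ with mean $(u,v)$. For coprime integers $p,q$, represent the generators by
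$$
x\mapsto\begin{pmatrix}e^q&0\\0&1\end{pmatrix},\qquad
y\mapsto\begin{pmatrix}1&0\\0&e^p\end{pmatrix}.
$$
The Lyapunov exponents are $qu$ and $pv$. The logarithmic slope between the two axes is a random walk on $\Z$ with mean $d=qu-pv$, so it is centered exactly when the spectrum is one point. In $n$ steps it visits the origin about $\sqrt n$ times if $|d|\le n^{-1/2}$, and about $1/|d|$ times otherwise.

We place one such slope at each of a sparse sequence of sites on a half-line, using every pair $(p,q)$ infinitely often. The $k$-th slope is reduced modulo a large integer and is called a \emph{register}. In terms of a rapidly growing parameter $M_k$, the earlier registers have about $M_k^2$ states in total, and the walk visits the $k$-th site about $M_k^5$ times before reaching the next one. So the $k$-th register contributes about
$$
M_k^{-2}\min\{M_k^{5/2},\,1/|d_k|\}
$$
to the expected number of returns to the starting point. This is large near a one-point spectrum and summable away from it. Placing a lamp at every point of the resulting graph turns recurrence into the vanishing of the entropy.

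The proof has four parts.

\begin{enumerate}
\item Algebraic structure (Section~\ref{sec:alg}). We define an action of $\Z^2\wr D_\infty$ on the tower of registers, and let $G$ be the associated lamplighter group. A centering argument shows that the acting group carries little entropy.

\item Analytical reduction (Section~\ref{sec:reduction}). Entropy and drift are controlled by the Green function of the action. Up to constants, this Green function is determined by the mean.

\item Random walk estimates (Section~\ref{sec:rw}). Fourier analysis in the registers expresses the Green function as a series with nonnegative terms. We estimate each term near and away from the corresponding one-point spectrum.

\item Choice of scale (Section~\ref{sec:proof}). A resonant mean makes infinitely many terms large, and a Diophantine mean makes the series converge. The last large term that survives a perturbation gives the H\"older bound.
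\end{enumerate}

Section~\ref{sec:prelim} states the two published theorems that we use.

\section{Preliminaries}\label{sec:prelim}

We recall two facts about walks of zero entropy and one about group actions. Unless stated otherwise, the constants $c,C>0$ depend only on $B$ and on a positive lower bound for the weights of $\mu$. In particular they are locally uniform on $\mathscr P(B)$.

\subsection{Entropy, drift and harmonic functions}

A function $f:G\to\R$ is \emph{$\mu$-harmonic} if $f(g)=\sum_{g'}\mu(g')f(gg')$ for all $g\in G$. The measure $\mu$ is \emph{Liouville} if every bounded $\mu$-harmonic function is constant.

\begin{thm}[Derriennic~\cite{Der80}, Kaimanovich, Vershik~\cite{KV83}]\label{thm:criterion}
A measure $\mu\in\mathscr P(B)$ is Liouville if and only if $h(\mu)=0$.
\end{thm}

\begin{thm}[Karlsson, Ledrappier~\cite{KL07}]\label{thm:KL}
If $\mu\in\mathscr P(B)$ is Liouville, then there is a homomorphism $\chi:G\to\R$ such that $|\chi(g)|\le|g|$ for all $g\in G$ and $\ell(\mu)=\sum_g\mu(g)\chi(g)$.
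\end{thm}

\subsection{Green functions and inverted orbits}

Let $G$ act transitively on the left on a countable set $X$ with base point $o$. For $\xi\in X$, the sequence $g_n\cdots g_1\xi$ is an irreducible Markov chain. Its Green function at the starting point is
$$
\Gr(\mu,\xi)=\sum_{n\ge0}\Prob(g_n\cdots g_1\xi=\xi)\in[1,\infty].
$$
We abbreviate $\Gr(\mu)=\Gr(\mu,o)$. The probability of never returning to $\xi$ equals $1/\Gr(\mu,\xi)$.

\begin{lemma}\label{lemma:orbit}
For each $\xi\in X$, with a constant that may also depend on $\xi$,
$$
\lim_{n\to\infty}\frac1n\,\E\,\#\{W_k\xi:0\le k<n\}=\frac1{\Gr(\mu,\xi)}\le\frac C{\Gr(\mu)}.
$$
\end{lemma}

\begin{proof}
The point $W_k\xi$ differs from all the earlier ones exactly when $g_{j+1}\cdots g_k\xi\ne\xi$ for every $0\le j<k$. Read the steps in the order $g_k,g_{k-1},\dots,g_1$. The event then says that the chain started at $\xi$ does not return within $k$ steps. Its probability decreases to $1/\Gr(\mu,\xi)$, and averaging over $k$ gives the limit.

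Now fix a path from $\xi$ to $o$ and a path from $o$ to $\xi$, with steps in $B$. Adding them at the two ends of a loop at $o$ shows that $\Gr(\mu,\xi)\ge c\,\Gr(\mu)$.
\end{proof}

\section{Algebraic structure of the group}\label{sec:alg}

In this section we construct $G$. We then show that its quotient without lamps has sublinear entropy for every $\mu$.

\subsection{The tower of registers}

List the vectors of $\Z^2$ with coprime coordinates as $\mathbf v_0,\mathbf v_1,\dots$, in order of nondecreasing supremum norm. Every positive integer occurs as a norm, so $\|\mathbf v_j\|_\infty\le j+1\le2^j$. For $k\ge1$ define
$$
(p_k,q_k)=\mathbf v_j\quad\text{if }k\equiv2^j\pmod{2^{j+1}}.
$$
Then $|p_k|,|q_k|\le k$, and every coprime pair occurs along an infinite arithmetic progression of indices. Put
$$
M_k=2^{3^k},\qquad N_k=M_k^4,\qquad R_k=M_k^5,\qquad L_1=0,\qquad L_{k+1}=L_k+R_k.
$$
Since $4(3+\dots+3^k)=6\cdot3^k-6$, we have
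\begin{equation}\label{eq:volume}
N_1\cdots N_k=M_k^6/64.
\end{equation}

Let $A=\bigoplus_{k\ge1}\Z/N_k\Z$, and let $e_k$ be the standard generator of the $k$-th summand. With $\N=\{0,1,2,\dots\}$, set
$$
X=\N\times A,\qquad o=(0,0).
$$
The first coordinate of a point of $X$ is its \emph{level}. Define four permutations of $X$.
\begin{itemize}
\item The involution $a$ exchanges the levels $2j$ and $2j+1$, for all $j\ge0$. The involution $b$ fixes level $0$ and exchanges the levels $2j+1$ and $2j+2$, for all $j\ge0$. Neither changes the $A$-coordinate.
\item The permutations $x$ and $y$ fix all points outside the levels $L_1,L_2,\dots$, and
$$
x(L_k,z)=(L_k,\,z+q_ke_k),\qquad y(L_k,z)=(L_k,\,z-p_ke_k).
$$
\end{itemize}

Let $D_\infty=\langle a,b\mid a^2,b^2\rangle$ and
$$
\Gamma=\Z^2\wr D_\infty=\Big(\bigoplus_{D_\infty}\Z^2\Big)\rtimes D_\infty .
$$
The group $\Gamma$ is generated by $a,b$ and a basis $x,y$ of the copy of $\Z^2$ at the identity. Its defining relations are $a^2=b^2=1$ and the commutation of all $D_\infty$-conjugates of $x$ and $y$. On $X$ these conjugates have the form $(j,z)\mapsto(j,z+f(j))$, so they do commute. Hence the four permutations define an action of $\Gamma$ on $X$. It is transitive, because $D_\infty$ is transitive on the levels and $p_k,q_k$ are coprime.

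\subsection{The lamplighter extension}

Define
$$
G=\Big(\bigoplus_X\Z/2\Z\Big)\rtimes\Gamma,\qquad
(\phi,w)(\phi',w')=(\phi+w\phi',\,ww'),
$$
where $(w\phi')(\xi)=\phi'(w^{-1}\xi)$. We view $\phi$ as a configuration of lamps on $X$, and $\supp\phi$ as the set of lit lamps. Let $\tau=(\delta_o,1)$. By transitivity,
$$
S=\{a,\,b,\,\tau,\,x,\,x^{-1},\,y,\,y^{-1}\}
$$
generates $G$. From now on $|\cdot|$ is the word length with respect to $S$. The group $G$ is solvable of derived length at most four, and it acts on $X$ through $\Gamma$.

Summing the $\Z^2$-coordinates of an element of $\Gamma$ gives a homomorphism $\pi=(\pi_1,\pi_2):G\to\Z^2$. It sends $x,y$ to the standard basis and $a,b,\tau$ to zero.

Right multiplication by $\tau$ switches one lamp and preserves $\pi$. Right multiplication by any other element of $S$ switches no lamp and changes $\pi$ by at most a unit vector. Therefore
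\begin{equation}\label{eq:length}
|g|\ge\#\supp\phi+\|\pi(g)\|_1\qquad\text{for every }g=(\phi,w)\in G.
\end{equation}

Fix $B$ and $\mu\in\mathscr P(B)$, and write $W_n=(\phi_n,w_n)$. Let $F\subset X$ be the union of the sets $\supp\phi$ over all $(\phi,w)\in B$. It is finite and nonempty. The step from $W_k$ to $W_{k+1}$ can switch only lamps in $w_kF$. In particular
\begin{equation}\label{eq:support}
\supp\phi_n\subset\bigcup_{0\le k<n}w_kF.
\end{equation}

\subsection{Centering on the dihedral group}

The next proof uses the centering device of~\cite{LV26}, here for a permutation group with two elements.

\begin{lemma}\label{lemma:base}
For every $n\ge1$ we have $H(w_n)\le C\sqrt n\,\log(2n)$.
\end{lemma}

\begin{proof}
Let $G$ act on $\R$ through its quotient $D_\infty$, with $a(t)=1-t$ and $b(t)=-t$. Every element acts as a map $t\mapsto\pm t+m$, and some element of $B$ reverses orientation. So the affine map $t\mapsto\sum_g\mu(g)g(t)$ has slope at most $1-c$. It therefore has a fixed point $t_0$, with $|t_0|\le C$. Since $W_n$ acts by an affine isometry, $W_n(t_0)$ is a martingale with increments bounded by $C$. Doob's inequality gives
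$$
\E\max_{k\le n}|W_k(t_0)|\le C\sqrt n .
$$

Write $w_n=(\psi_n,\zeta_n)$, with $\psi_n:D_\infty\to\Z^2$ and $\zeta_n\in D_\infty$. Let $\rho_n$ be the maximum of the lengths of $\zeta_0,\dots,\zeta_n$ as words in $a,b$. The length of $\zeta_k$ is at most $2|W_k(t_0)|+C$, so $\E\rho_n\le C\sqrt n$.

The function $\psi_n$ has entries bounded by $Cn$. It is supported in the ball of radius $\rho_n+C$ of $D_\infty$, which has at most $2\rho_n+C$ elements. Given $\rho_n$, there are thus at most $(Cn)^{C(\rho_n+1)}$ possibilities for $w_n$. Also, $\rho_n$ takes at most $Cn$ values. Hence
$$
H(w_n)\le H(\rho_n)+H(w_n\mid\rho_n)\le C(1+\E\rho_n)\log(2n).\qedhere
$$
\end{proof}

\section{Reduction to a Green function}\label{sec:reduction}

By Lemma~\ref{lemma:base}, any linear growth of the entropy must come from the lamps on $X$. We first relate these lamps to $\Gr(\mu)$. Then we replace $\mu$ by a measure on $S$ that depends on two parameters only.

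\subsection{Counting lit lamps}

Define the rate at which lamps are lit by
$$
\sigma(\mu)=\liminf_{n\to\infty}\frac1n\,\E\,\#\supp\phi_n\in[0,\#F].
$$

\begin{lemma}\label{lemma:lamps}
For every $\mu\in\mathscr P(B)$,
$$
\sigma(\mu)\le\frac C{\Gr(\mu)},\qquad
\ell(\mu)\ge\|\bar\mu\|_1+\sigma(\mu),\qquad
h(\mu)\le C\,\sigma(\mu)^{1/5}.
$$
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:support} and Lemma~\ref{lemma:orbit}, applied to each $\xi\in F$. The second follows from \eqref{eq:length}, since $\E\|\pi(W_n)\|_1\ge n\|\bar\mu\|_1$.

For the third, fix $m\ge1$ and let $n\ge m$. Put $Y=(w_{jm})_{0\le j\le n/m}$. It is a function of $\lfloor n/m\rfloor$ independent copies of $w_m$, so
$$
H(Y)\le\frac nm\,H(w_m).
$$
Given $Y$, there are at most $(\#B)^m$ possibilities for $w_n$, so $H(w_n\mid Y)\le m\log\#B$.

By \eqref{eq:support}, all lit lamps lie in the union of the sets $w_{jm}B^iF$, with $0\le j\le n/m$ and $0\le i<m$. This union is determined by $Y$. It has at most $Jn$ points, where $J=2\,\#F\,(\#B)^m$. Enlarge it to a list of exactly $Jn$ distinct points, again determined by $Y$. Given $Y$, the configuration $\phi_n$ is described by the $Jn$ states of the lamps in this list.

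Let $\eta(t)=-t\log t-(1-t)\log(1-t)$. This function is concave and satisfies $\eta(t)\le t\log(e/t)$. Subadditivity of entropy and concavity give
$$
H(\phi_n\mid Y)\le Jn\,\eta\Big(\frac{\E\,\#\supp\phi_n}{Jn}\Big).
$$
Add the three bounds, divide by $n$, and let $n\to\infty$ along a sequence realizing $\sigma=\sigma(\mu)$. Using Lemma~\ref{lemma:base} and $\sigma\log(1/\sigma)\le\sqrt\sigma$, we get
$$
h(\mu)\le\frac{H(w_m)}m+\sigma\log\frac{eJ}\sigma
\le C\big(m^{-2/5}+m\sigma+\sqrt\sigma\,\big).
$$
Here $\sigma\log(eJ/\sigma)$ is read as $0$ when $\sigma=0$. In that case let $m\to\infty$. Otherwise take $m=\lceil\sigma^{-1/2}\rceil$.
\end{proof}

\begin{prop}\label{prop:dichotomy}
Let $\mu\in\mathscr P(B)$.
\begin{enumerate}[label=(\roman*)]
\item If $\Gr(\mu)=\infty$, then $h(\mu)=0$ and $\ell(\mu)=\|\bar\mu\|_1$.
\item If $\Gr(\mu)<\infty$, then $h(\mu)>0$ and $\ell(\mu)>\|\bar\mu\|_1$.
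\end{enumerate}
\end{prop}

\begin{proof}
(i) Lemma~\ref{lemma:lamps} gives $h(\mu)=0$ and $\ell(\mu)\ge\|\bar\mu\|_1$. By Theorem~\ref{thm:criterion}, $\mu$ is Liouville. Let $\chi$ be the homomorphism of Theorem~\ref{thm:KL}. It vanishes on the involutions $a,b,\tau$, so $\chi=\chi(x)\pi_1+\chi(y)\pi_2$. As $|\chi(x)|,|\chi(y)|\le1$, it follows that $\ell(\mu)\le\|\bar\mu\|_1$.

(ii) The chain on $X$ is transient. So for every $\xi'\in X$,
$$
\sum_{k\ge0}\Prob(\xi'\in w_kF)\le\sum_{\xi\in F}\sum_{k\ge0}\Prob(g_k\cdots g_1\xi=\xi')<\infty.
$$
By the Borel--Cantelli lemma, almost surely each lamp is switched finitely many times. For $g\in G$, let $f(g)$ be the probability that the lamp at $o$ of $gW_n$ is lit for all large $n$. Then $f$ is bounded and harmonic. Moreover $f(\tau g)=1-f(g)$, since left multiplication by $\tau$ switches the lamp at $o$. If $f$ were constant, it would therefore equal $1/2$.

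On the other hand, $f(W_n)$ is the conditional probability, given the first $n$ steps, that the lamp at $o$ is eventually lit. By L\'evy's zero--one law it converges almost surely to $0$ or $1$. So $f$ is not constant, and $h(\mu)>0$ by Theorem~\ref{thm:criterion}. The third inequality of Lemma~\ref{lemma:lamps} now gives $\sigma(\mu)>0$, and the second gives $\ell(\mu)>\|\bar\mu\|_1$.
\end{proof}

\subsection{Comparison with a model measure}

For $u,v\in[-1,1]$ define $\nu_{u,v}\in\mathscr P(S)$ by
$$
\nu_{u,v}(a)=\nu_{u,v}(b)=\nu_{u,v}(\tau)=\frac17,\qquad
\nu_{u,v}(x^{\pm1})=\frac{1\pm u/2}7,\qquad
\nu_{u,v}(y^{\pm1})=\frac{1\pm v/2}7 .
$$
Its mean is $(u,v)/7$. Fix $\alpha=\alpha(B)\in(0,1]$ such that $\alpha\|\pi(g)\|_\infty\le1$ for all $g\in B$.

\begin{lemma}\label{lemma:compare}
Let $\mu\in\mathscr P(B)$ and $(u,v)=\alpha\bar\mu$. Then
$$
c\,\Gr(\nu_{u,v})\le\Gr(\mu)\le C\,\Gr(\nu_{u,v}).
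$$
\end{lemma}

\begin{proof}
Write $\nu=\nu_{u,v}$. On the real Hilbert space $\ell^2(X)$, let $U_g$ be the isometry with $U_g\delta_\xi=\delta_{g\xi}$. Put
$$
T_\mu=\sum_g\mu(g)U_g,\qquad \mathcal E(f)=\sum_{s\in S}\|f-U_sf\|^2 .
$$
The triangle inequality gives $\|f-U_gf\|\le|g|\,\mathcal E(f)^{1/2}$. Every element of $S$ is a product of elements of $B$, so it also gives
\begin{equation}\label{eq:coercive}
\langle(I-T_\mu)f,f\rangle=\frac12\sum_g\mu(g)\|f-U_gf\|^2\ge c\,\mathcal E(f).
\end{equation}
The same holds for $\nu$.

Call a bounded operator $Q$ \emph{tame} if $|\langle Qf,f'\rangle|\le C_Q\,\mathcal E(f)^{1/2}\mathcal E(f')^{1/2}$ for some $C_Q$ and all $f,f'$. Tame operators form a linear subspace. We have
$$
U_{gg'}-I=(U_g-I)+(U_{g'}-I)+(U_g-I)(U_{g'}-I).
$$
The last term is tame, since its bilinear form is $\langle(U_{g'}-I)f,(U_{g^{-1}}-I)f'\rangle$. Hence $g\mapsto U_g-I$ is a homomorphism from $G$ to the real vector space of bounded operators modulo tame ones. It must vanish on the involutions $a,b,\tau$. Consequently,
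$$
U_g-I-\pi_1(g)(U_x-I)-\pi_2(g)(U_y-I)
$$
is tame for every $g\in G$. Average this over $\mu$ and over $\nu$. With $\beta=\alpha/7$ we have $\bar\nu=\beta\bar\mu$, so the operator $(I-T_\nu)-\beta(I-T_\mu)$ is tame. Its constant depends only on $B$.

For $0<\varepsilon<1$ put
$$
A_\mu=(1+\varepsilon)I-T_\mu,\qquad A_\nu=(1+\varepsilon)I-T_\nu,\qquad
\|f\|_\varepsilon^2=\varepsilon\|f\|^2+\mathcal E(f).
$$
Let $f=A_\mu^{-1}\delta_o$ and $f'=(A_\nu^*)^{-1}\delta_o$. The Neumann series shows that $f(o)$ and $f'(o)$ are positive, and that they increase to $\Gr(\mu)$ and $\Gr(\nu)$ as $\varepsilon\downarrow0$. By \eqref{eq:coercive},
$$
\|f\|_\varepsilon^2\le C\langle A_\mu f,f\rangle=Cf(o),\qquad
\|f'\|_\varepsilon^2\le C\langle f',A_\nu^*f'\rangle=Cf'(o).
$$
Since $A_\nu-\beta A_\mu$ is the sum of a tame operator and $(1-\beta)\varepsilon I$,
$$
|f(o)-\beta f'(o)|=|\langle(A_\nu-\beta A_\mu)f,f'\rangle|
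\le C\|f\|_\varepsilon\|f'\|_\varepsilon\le C\sqrt{f(o)f'(o)}.
$$
So $r=\sqrt{f(o)/f'(o)}$ satisfies $|r-\beta/r|\le C$. This bounds $r$ above and below, uniformly in $\varepsilon$. Let $\varepsilon\downarrow0$.
\end{proof}

\section{Random walk estimates}\label{sec:rw}

It remains to estimate $\Gr(\nu_{u,v})$. Throughout this section $u,v\in[-1,1]$ are fixed, the constants are absolute, and
$$
d_k=d_k(u,v)=q_ku-p_kv .
$$
Thus $|d_k|$ is the Lyapunov gap of the $k$-th diagonal representation in the outline.

\subsection{A series for the Green function}

The Fourier symbol of the $k$-th slope is
$$
V_k(\theta)=|1-e^{\ii q_k\theta}|^2+|1-e^{\ii p_k\theta}|^2
-\ii\,\big(u\sin(q_k\theta)-v\sin(p_k\theta)\big).
$$
Note that $\re V_k\ge0$ and $V_k(0)=0$. Let
$$
\Theta_k=\{2\pi j/N_k:\ -N_k/2<j\le N_k/2\}
$$
be the set of frequencies of the $k$-th register. For $K\ge1$, let $\Gr_K$ be the expected number of visits to $o$, including time $0$, before the chain started at $o$ first reaches level $L_{K+1}$. By monotone convergence, $\Gr_K$ increases to $\Gr(\nu_{u,v})$.

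\begin{lemma}\label{lemma:series}
For each $K\ge1$ there are complex random variables $\omega_1,\dots,\omega_K$, with $\re\omega_k>0$ and $|\omega_k|\le M_k^{-5}$, such that
\begin{equation}\label{eq:series}
\Gr_K=448\sum_{k=1}^K\frac{M_k^5+\Sigma_{k,K}}{M_k^6},
\qquad\text{where}\quad
\Sigma_{k,K}=\sum_{\theta\in\Theta_k\setminus\{0\}}\E\,\re\frac1{V_k(\theta)+\omega_k}.
\end{equation}
Every term in these sums is nonnegative.
\end{lemma}

\begin{proof}
Until the chain reaches level $L_{K+1}$, only the first $K$ registers can change. Let $\theta_1,\dots,\theta_K$ be independent, with $\theta_k$ uniform on $\Theta_k$. Define a matrix $P_\theta$ on the levels $\{0,\dots,L_{K+1}-1\}$ as follows. Its $(j,j')$ entry is the sum over the steps from level $j$ to level $j'$ of their probabilities, each multiplied by $\exp(\ii\sum_k\theta_kt_k)$, where $t_k$ is the increment of the $k$-th register.

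The entries of $P_\theta$ are dominated in modulus by those of $P_0$. The latter is the transition matrix of the level killed at $L_{K+1}$, and it has spectral radius less than one. Fourier inversion in the registers therefore gives
$$
\Gr_K=\E\,(I-P_\theta)^{-1}(0,0).
$$
From the definition of the action,
$$
7(I-P_\theta)=\Delta+\sum_{k=1}^KV_k(\theta_k)\mathbf 1_{\{L_k\}}.
$$
Here $\Delta f(j)=\sum_{j'}(f(j)-f(j'))$, the sum running over the neighbors $j'$ of $j$ in $\N$, with the convention $f(L_{K+1})=0$.

Let $f$ solve $7(I-P_\theta)f=\delta_0$, so that $\Gr_K=7\,\E f(0)$. Then $f$ is affine on each interval $[L_k,L_{k+1}]$. Put $I_0=1$ and $I_k=(f(L_k)-f(L_{k+1}))/R_k$. The equation at $L_k$ reads
$$
I_{k-1}=I_k+V_k(\theta_k)f(L_k).
$$
Starting from $z_{K+1}=0$, define
$$
\omega_k=\frac1{R_k+z_{k+1}},\qquad z_k=\frac1{V_k(\theta_k)+\omega_k},\qquad k=K,\dots,1.
$$
By downward induction, $\re\omega_k>0$, $|\omega_k|\le1/R_k$ and $\re z_k>0$. In particular these numbers are well defined.

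A second downward induction gives $f(L_k)=z_kI_{k-1}$. Indeed, this holds for $k=K+1$. If it holds for $k+1$, then $f(L_k)=(R_k+z_{k+1})I_k$, and so $I_{k-1}=(V_k(\theta_k)+\omega_k)f(L_k)$. For $k=1$ we obtain $f(0)=z_1$. Since $\Gr_K$ is real, $\Gr_K=7\,\E\re z_1$.

The variables $z_{k+1}$ and $\omega_k$ are independent of $\theta_k$. If $\theta_k=0$, then $z_k=R_k+z_{k+1}$. Averaging over $\theta_k$ gives
$$
\E\re z_k=\frac1{N_k}\big(R_k+\E\re z_{k+1}+\Sigma_{k,K}\big).
$$
Iterating this identity and using \eqref{eq:volume} proves \eqref{eq:series}. The terms are nonnegative because $\re(V_k(\theta)+\omega_k)>0$.
\end{proof}

\subsection{Estimates for the slopes}

The next lemma is the Fourier form of the competition between the mean of a slope and its diffusive spreading.

\begin{lemma}\label{lemma:symbol}
For every $k\ge1$ and $|\theta|\le\pi$,
$$
\re V_k(\theta)\ge\frac{\theta^2}{5k^2},\qquad
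|V_k(\theta)+\ii d_k\theta|\le3k^2\theta^2,\qquad
|V_k(\theta)|\ge\frac{|d_k\theta|}{16k^4}.
$$
\end{lemma}

\begin{proof}
Choose integers $r,r'$ with $rq_k+r'p_k=1$ and $|r|,|r'|\le k$. Then
$$
\frac2\pi|\theta|\le|1-e^{\ii\theta}|
\le k\big(|1-e^{\ii q_k\theta}|+|1-e^{\ii p_k\theta}|\big)
\le k\sqrt{2\re V_k(\theta)}.
$$
As $\pi^2<10$, this proves the first inequality.

The bounds $|1-e^{\ii t}|\le|t|$ and $|\sin t-t|\le t^2/2$ give
$$
\re V_k(\theta)\le2k^2\theta^2,\qquad|\im V_k(\theta)+d_k\theta|\le k^2\theta^2 .
$$
These imply the second inequality. Finally, the first two together give
$$
|d_k\theta|\le|V_k(\theta)|+3k^2\theta^2\le(1+15k^4)|V_k(\theta)|.\qedhere
$$
\end{proof}

\subsection{Proof of the recurrence estimate}

\begin{prop}[Recurrence]\label{prop:near}
If $|d_k|\le M_k^{-5/2}$ for some $k\ge1$, then $\Gr(\nu_{u,v})\ge c\,M_k^{1/3}$.
\end{prop}

\begin{proof}
Write $M=M_k$ and apply Lemma~\ref{lemma:series} with $K=k$. The set $\Theta_k$ has spacing $2\pi M^{-4}$, and $M\ge8$. So it has at least $M^{3/2}/10$ points in the interval $[M^{-5/2},2M^{-5/2}]$. At each such point, Lemma~\ref{lemma:symbol} gives
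$$
\re(V_k(\theta)+\omega_k)\ge\frac{M^{-5}}{5k^2},\qquad
|V_k(\theta)+\omega_k|\le(2+12k^2+1)M^{-5}\le15k^2M^{-5}.
$$
Since $\re(1/z)=\re z/|z|^2$, each of these points contributes at least $ck^{-6}M^5$ to $\Sigma_{k,k}$. Hence $\Sigma_{k,k}\ge ck^{-6}M^{13/2}$. Discarding the other terms of \eqref{eq:series}, we get
$$
\Gr(\nu_{u,v})\ge\Gr_k\ge ck^{-6}M_k^{1/2}.
$$
The conclusion follows because $k^{-6}M_k^{1/6}$ is bounded below by a positive constant.
\end{proof}

\subsection{Proof of the transience estimate}

\begin{prop}[Transience]\label{prop:far}
If $|d_k|\ge M_k^{-1/2}$ for all large $k$, then $\Gr(\nu_{u,v})<\infty$.
\end{prop}

\begin{proof}
For every $k$, the inequality $\re(1/z)\le1/\re z$, valid when $\re z>0$, gives
$$
\Sigma_{k,K}\le\sum_{\theta\in\Theta_k\setminus\{0\}}\frac1{\re V_k(\theta)}<\infty.
$$
This bound does not depend on $K$. So it is enough to consider large $k$.

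For such $k$ and for $\theta=2\pi j/N_k\in\Theta_k\setminus\{0\}$, Lemma~\ref{lemma:symbol} gives
$$
|V_k(\theta)|\ge\frac{|j|}{3k^4M_k^{9/2}}\ge2M_k^{-5}\ge2|\omega_k|.
$$
Thus $|V_k(\theta)+\omega_k|\ge|V_k(\theta)|/2$. Summing over $j$,
$$
\Sigma_{k,K}\le12\,k^4M_k^{9/2}(1+\log N_k)\le M_k^5
$$
for all large $k$ and all $K\ge k$. Since $\sum_kM_k^{-1}<\infty$, formula \eqref{eq:series} shows that $\Gr_K$ is bounded in $K$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We now combine the estimates of Section~\ref{sec:rw} with the reductions of Section~\ref{sec:reduction}.

\subsection{Resonant and Diophantine means}

\begin{prop}\label{prop:green}
Let $\mu\in\mathscr P(B)$.
\begin{enumerate}[label=(\roman*)]
\item If $\bar\mu$ is resonant, then $\Gr(\mu)=\infty$. Moreover, there are $c,\gamma'>0$, depending on $\mu$, such that $\Gr(\mu')\ge c\,\|\mu'-\mu\|_1^{-\gamma'}$ for every $\mu'\ne\mu$ in a neighborhood of $\mu$ in $\mathscr P(B)$.
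\item If $\bar\mu$ is Diophantine, then $\Gr(\mu)<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $(u,v)=\alpha\bar\mu$. This vector is resonant, or Diophantine, exactly when $\bar\mu$ is.

(i) Choose a coprime pair $(p,q)$ with $qu=pv$. The indices $k$ with $(p_k,q_k)=(p,q)$ form an infinite arithmetic progression $\Lambda$. Let $m$ be its common difference. We have $d_k(u,v)=0$ for every $k\in\Lambda$. Proposition~\ref{prop:near} gives $\Gr(\nu_{u,v})=\infty$, and so $\Gr(\mu)=\infty$ by Lemma~\ref{lemma:compare}.

Now let $\mu'\ne\mu$ be close to $\mu$. Put $(u',v')=\alpha\bar\mu'$ and $\delta=(|p|+|q|)\|\mu'-\mu\|_1$. By the choice of $\alpha$, we have $|d_k(u',v')|\le\delta$ for every $k\in\Lambda$. As $\delta$ is small and positive, there is a largest $k\in\Lambda$ with $\delta\le M_k^{-5/2}$. For this index,
$$
\delta>M_{k+m}^{-5/2}=M_k^{-5\cdot3^m/2}.
$$
Lemma~\ref{lemma:compare}, whose constants are locally uniform, and Proposition~\ref{prop:near} give
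$$
\Gr(\mu')\ge c\,M_k^{1/3}\ge c\,\delta^{-\gamma'},\qquad\gamma'=\frac2{15\cdot3^m}.
$$

(ii) Since $|p_k|+|q_k|\le2k$, there are $c,\kappa>0$ such that $|d_k(u,v)|\ge c(2k)^{-\kappa}$ for all $k$. This exceeds $M_k^{-1/2}$ for large $k$. Apply Proposition~\ref{prop:far} and Lemma~\ref{lemma:compare}.
\end{proof}

\subsection{Concluding the theorem}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take the group, the word length and the homomorphism of Section~\ref{sec:alg}. Propositions~\ref{prop:dichotomy} and~\ref{prop:green} give part (ii) and the two equalities in part (i).

If $\bar\mu$ is resonant and $\mu'$ is close to $\mu$, then Lemma~\ref{lemma:lamps} and Proposition~\ref{prop:green}(i) give
$$
h(\mu')\le C\,\Gr(\mu')^{-1/5}\le C\|\mu'-\mu\|_1^{\gamma'/5}.
$$
Since $h\le\log\#B$, this bound extends to all of $\mathscr P(B)$ after increasing $C$. That completes part (i).

It remains to prove (iii). The set $\pi(B)$ generates $\Z^2$ as a semigroup, so it is not contained in an affine line. Hence the affine map $\mu\mapsto\bar\mu$ has rank two on $\mathscr P(B)$. It follows that $\bar\mu$ is Diophantine for Lebesgue-almost every $\mu\in\mathscr P(B)$.

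Fix such a $\mu$, and choose measures $\mu_n\in\mathscr P(B)$ with rational weights that converge to it. Their means are rational, hence resonant. By parts (i) and (ii),
$$
\lim_{n\to\infty}h(\mu_n)=0<h(\mu)
\qquad\text{and}\qquad
\lim_{n\to\infty}\ell(\mu_n)=\|\bar\mu\|_1<\ell(\mu).
$$
So both functions are discontinuous at $\mu$.
\end{proof}

\begin{rmk}
The discontinuity is already visible on the segment $u\mapsto\nu_{u,1}$ in $\mathscr P(S)$, along which only the weights of $x$ and $x^{-1}$ vary. The entropy vanishes at every rational $u\in[-1,1]$. It is positive at every irrational $u\in[-1,1]$ that is not a Liouville number, for instance at $u=1/\sqrt2$.
\end{rmk}

\end{document}
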